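\documentclass[a4paper]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\into}{\hookrightarrow}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\xx}{\mathbf x}
\newcommand{\bb}{\mathsf b}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title{\textbf{Polydisc embeddings and equivariant disc counts}}
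\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a symplectic embedding $P(a_1,\dots,a_n)\into P(b_1,\dots,b_n)$ of polydiscs, with factors listed in increasing order, forces $b_i\geq\min(a_i,2a_1)$ for every $i$. When $a_n\leq2a_1$, an embedding therefore exists only if the inclusion does. This is the polydisc version of Schlenk's rigidity theorem for ellipsoids, and it was previously known in dimension four. For embeddings into balls the corresponding statement fails from dimension six on. We show that the optimal ball for $P(a_1,a_2,a_3)$ with $a_3\leq2a_1$ has capacity $2a_1+a_3$, and we determine in every dimension when the inclusion of a polydisc into a ball is optimal. The obstructions come from an enumerative form of the $S^1$-equivariant argument of Faisal and Li, together with the monodromy theorem.
\end{abstract}

\section{Introduction}

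\subsection{Background}

Let $B^{2n}(R)=\{z\in\C^n\mid\pi|z|^2<R\}$ be the ball of capacity $R$. For $0<a_1\leq\dots\leq a_n$, the associated \textit{polydisc} is
\[
P(a)=P(a_1,\dots,a_n)=B^2(a_1)\times\dots\times B^2(a_n),
\]
and $C^{2n}(R)=P(R,\dots,R)$ is the \textit{cube}. The factors of a polydisc are always listed in increasing order, and $\into$ denotes a symplectic embedding.

Schlenk \cite{Sc} proved a rigidity theorem for ellipsoids that are pinched between two balls whose capacities have ratio less than $2$: one such ellipsoid embeds into another only if it is contained in it after a permutation of the coordinates. His proof uses the first $n$ Ekeland--Hofer capacities. As he pointed out, it says nothing about polydiscs, whose capacities depend on $a_1$ alone. He proposed the following notion of higher order rigidity.

\begin{definition}[\cite{Sc}]
The polydisc $P(a)$ is $i$-reducible if $P(a)\into C^{2i}(R)\times\C^{n-i}$ for some $R<a_i$.
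\end{definition}

We study two problems which go back to that paper.

\begin{problem}\label{problem:polydisc}
Which polydiscs are $i$-reducible? In particular, if $a_n\leq2a_1$, does $P(a)\into P(b)$ imply that $a_i\leq b_i$ for all $i$?
\end{problem}

\begin{problem}\label{problem:ball}
Compute $\rho(a):=\inf\{R\mid P(a)\into B^{2n}(R)\}$. In particular, when is the inclusion optimal, so that $\rho(a)=a_1+\dots+a_n$?
\end{problem}

The constant $2$ comes from symplectic folding. By \cite{Sc}, Theorem 2B, for $a_2>2a_1$ and $\epsilon>0$ we have
\begin{equation}\label{eq:fold}
P(a_1,a_2)\into C^4\left(a_1+\tfrac{a_2}{2}+\epsilon\right),\qquad P(a_1,a_2)\into B^4\left(2a_1+\tfrac{a_2}{2}+\epsilon\right).
\end{equation}
On the side of obstructions, the following is known.

\begin{itemize}
\item Gromov (1985) \cite{Gr} showed that no polydisc is $1$-reducible. Floer--Hofer--Wysocki (1994) \cite{FHW} classified polydiscs up to symplectomorphism. The Ekeland--Hofer capacities \cite{EH}, the Gutt--Hutchings capacities \cite{GH} and the Lagrangian capacity \cite{CM,FL} all give $\rho(a)\geq na_1$.
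\item In dimension four, Hind--Lisi (2015) \cite{HL} proved $\rho(1,2)=3$. Hutchings (2016) \cite{Hu} showed that for $a_2\leq2a_1$ the inclusions into the ball and the cube are optimal. The work of Hind--Opshtein (2020) \cite{HO} on Lagrangian tori covers all four-dimensional polydisc targets, and \cite{HK2,HZ} (2026) treat many other four-dimensional toric targets.
\item In higher dimensions, Guth (2008) \cite{Gu} embedded $P(1,S,\dots,S)$ into $C^4(R)\times\C^{n-2}$ with $R$ independent of $S$. Hind--Kerman (2014) \cite{HK1} proved that the optimal constant is $2$, and that it is $3$ for $B^4(R)\times\C^{n-2}$. Irvine (2019) \cite{Ir} treated stabilized embeddings between four-dimensional polydiscs.
\end{itemize}

These sharp results all constrain a factor of the target of dimension at most four. To our knowledge, Problem \ref{problem:polydisc} has been open for $i\geq3$.

\subsection{Summary of results}

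Our main obstruction applies to any product of balls.

\begin{theorem}\label{theorem:main}
Let $n_1,\dots,n_s$ be positive integers with sum $k\leq n$, and put
\begin{equation}\label{eq:Y}
Y=B^{2n_1}(R_1)\times\dots\times B^{2n_s}(R_s)\times\C^{n-k}.
\end{equation}
If $P(a_1,\dots,a_n)\into Y$, then for at least one $l$ we have
\[
R_l\geq(n_l-1)a_1+\min(a_k,2a_1).
\]
\end{theorem}

\begin{corollary}\label{corollary:polydisc}
If $P(a)\into P(b)$, then $b_i\geq\min(a_i,2a_1)$ for all $i$. In particular, when $a_n\leq2a_1$, we have $P(a)\into P(b)$ if and only if $a_i\leq b_i$ for all $i$.
\end{corollary}

\begin{corollary}\label{corollary:reducible}
Let $i\geq2$. A polydisc with $a_i\leq2a_1$ is not $i$-reducible. A polydisc with $a_{i-1}<a_i$ is $i$-reducible if and only if $a_i>2a_1$.
\end{corollary}

In view of dimension four, one might expect that the inclusion into a ball is also optimal whenever $a_n\leq2a_1$. The next theorem shows that this fails for polydiscs arbitrarily close to a cube.

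\begin{theorem}\label{theorem:embedding}
$P(a_1,a_2,a_3)\into B^6(R)$ for every $R>2a_1+a_3$.
\end{theorem}

\begin{corollary}\label{corollary:ball}
Let $n\geq3$.
\begin{itemize}
\item[(i)] If $a_1=\dots=a_{n-2}$ and $a_n\leq2a_1$, then $\rho(a)=(n-1)a_1+a_n$. In particular, $\rho(a_1,a_2,a_3)=2a_1+a_3$ whenever $a_3\leq2a_1$.
\item[(ii)] The inclusion $P(a)\subset B^{2n}(a_1+\dots+a_n)$ is optimal if and only if $a_1=\dots=a_{n-1}$ and $a_n\leq2a_1$.
\end{itemize}
\end{corollary}

\begin{remark}
This answers the second question of each problem in every dimension. We do not decide $i$-reducibility when $a_{i-1}=a_i>2a_1$, and we compute $\rho(a)$ only in the range of Corollary \ref{corollary:ball}, (i).
\end{remark}

The proof of Theorem \ref{theorem:main} starts from an idea of Faisal and Li \cite{FL}. They use the $S^1$-equivariant Maurer--Cartan element of an aspherical Lagrangian to express the $d$-th equivariant class of the constant loops in terms of holomorphic discs. A degree count shows that at least $d$ discs must appear, and they deduce an area bound. We work with the cyclic Fukaya algebra of a torus, where a similar degree count leaves only discs of Maslov index $2$. Instead of the total area of these discs we record their exact count, for all $d$ at once.

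To state the outcome, fix $Y$ as in (\ref{eq:Y}) and write $v_i^\pm=\max(\pm v_i,0)$. For $(v,d)\in\Z^n\times\Z_{\geq0}^s$ put
\[
m(v,d)=\sum_iv_i+\sum_l(n_l+1)d_l,
\]
and consider the inequality
\begin{equation}\label{eq:area}
\sum_ia_iv_i^-\leq\sum_lR_ld_l.
\end{equation}
Let $S$ be the set of pairs $(v,d)$ which satisfy (\ref{eq:area}) and have $m(v,d)=1$. Put $M=k+s$.

\begin{theorem}\label{theorem:potential}
Suppose that $a_1=1$, that $R_l<n_l+1$ for all $l$, and that a neighbourhood of the closure of $P(a)$ embeds symplectically into $Y$. Then there is a Laurent polynomial
\[
W=\sum_{(v,d)\in S}c_{v,d}\,z^vq^d,\qquad c_{v,d}\in\C,
\]
such that for every $j\geq1$ the coefficient of $z^0(q_1\cdots q_s)^j$ in $W^{Mj}$ equals $(Mj)!/(j!)^M$.
\end{theorem}

The polynomial $W$ is the disc potential of a torus in the embedded polydisc. Theorem \ref{theorem:potential} has two close predecessors. Tonkonog \cite{To} identified the constant terms of the powers of the potential of a monotone torus in a closed monotone manifold with quantum periods. Shelukhin--Tonkonog--Vianna \cite{STV} related the Newton polytope of the potential to the flux of Lagrangian isotopies. We need to allow the factor $\C^{n-k}$ and to keep track of the degrees $d_l$, so we give an independent proof. Virtual techniques enter only through a theorem of Fukaya \cite{Fu}, quoted as Theorem \ref{theorem:Fukaya}.

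Section \ref{section:bound} derives Theorem \ref{theorem:main} from Theorem \ref{theorem:potential}, and Section \ref{section:corollaries} proves the corollaries. Sections \ref{section:discs} and \ref{section:cyclic} provide the geometric and algebraic input for Theorem \ref{theorem:potential}, which is proved in Section \ref{section:proof}. Section \ref{section:quadric} proves Theorem \ref{theorem:embedding} and can be read on its own.

\section{Bounding the size of the target}\label{section:bound}

In this section we assume Theorem \ref{theorem:potential}. We first note that every pair $(v,d)$ satisfying (\ref{eq:area}) also satisfies
\begin{equation}\label{eq:index}
m(v,d)\geq\sum_iv_i^++\sum_i(a_i-1)v_i^-+\sum_l(n_l+1-R_l)d_l.
\end{equation}
If $a_1=1$ and $R_l<n_l+1$, all terms on the right are non-negative. Moreover, $d=0$ forces $v^-=0$ by (\ref{eq:area}). Hence
\begin{equation}\label{eq:positive}
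m(v,d)\geq1\quad\text{for every non-zero pair satisfying (\ref{eq:area})}.
\end{equation}
The set $S$ is finite, since (\ref{eq:index}) bounds $d$ and $v^+$, and then (\ref{eq:area}) bounds $v^-$.

We will show that if the target is too small, $W$ has too few variables to produce the numbers $(Mj)!/(j!)^M$. The next lemma applies a standard argument from the theory of periods of rational functions.

\begin{lemma}\label{lemma:variables}
Let $M\geq2$ and $f\in\C[x_1^{\pm1},\dots,x_p^{\pm1}]$. Suppose that the constant term of $f^N$ is $(Mj)!/(j!)^M$ for $N=Mj$, and is zero if $M$ does not divide $N$. Then $p\geq M-1$.
\end{lemma}

\begin{proof}
The cases $N=1$ and $N=M$ show that $f$ is not constant. So $p\geq1$, and we may assume $M\geq3$. The generating series of the constant terms is
\[
\varpi(t)={}_{M-1}F_{M-2}\left(\tfrac1M,\dots,\tfrac{M-1}{M};1,\dots,1;M^Mt^M\right).
\]
The hypergeometric equation with these parameters has order $M-1$. No upper parameter is congruent to a lower one modulo $\Z$, so its monodromy representation is irreducible. It is generated by the local monodromies $h_0$ and $h_1$ at $0$ and $1$, and $h_0$ is a single unipotent Jordan block (\cite{BH}, Section 3). After the substitution $t\mapsto M^Mt^M$, the monodromy group still contains $h_0^M$ and $h_1$. Since $h_0$ is a polynomial in $h_0^M$, the representation remains irreducible. Thus the analytic continuations of $\varpi$ span an irreducible local system $\mathbb S$ of rank $M-1$, whose monodromy at $t=0$ is a single Jordan block.

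On the other hand, for small $t$,
\[
\varpi(t)=\frac1{(2\pi\sqrt{-1})^p}\int_{|x_1|=\dots=|x_p|=1}\frac{1}{1-tf}\,\frac{\dd x_1}{x_1}\cdots\frac{\dd x_p}{x_p}.
\]
Put $Z_t=\{tf=1\}\subset(\C^*)^p$. Away from finitely many $t$, the $Z_t$ are smooth, the pairs $((\C^*)^p,Z_t)$ form a locally trivial family, and the $Z_t$ have a simultaneous normal crossing compactification. The integral exhibits $\mathbb S$ as a subquotient of the middle term of the exact sequence of local systems
\[
H_{p-1}(Z_t;\C)\to H_p\left((\C^*)^p\setminus Z_t;\C\right)\to H_p\left((\C^*)^p;\C\right).
\]
The last term is constant, and $\mathbb S$ is irreducible of rank at least $2$. So $\mathbb S$ is a subquotient of $H_{p-1}(Z_t;\C)$. By the weight spectral sequence of the compactification, $\mathbb S$ is then a subquotient of the homology of a smooth projective family with fibres of dimension at most $p-1$. The monodromy theorem \cite{La} says that the local monodromies of such a family have Jordan blocks of size at most $p$. Hence $M-1\leq p$.
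\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Suppose that the inequality fails for every $l$. It still fails after shrinking $P(a)$ slightly, so we may assume that a neighbourhood of the closure of $P(a)$ embeds into $Y$. Rescale so that $a_1=1$, and put $c=\min(a_k,2)-1\in[0,1]$. Then
\[
n_l+1-R_l>1-c\geq0\quad\text{for all }l.
\]
Let $W$ be given by Theorem \ref{theorem:potential}.

Suppose that $(v,d)\in S$ has $v_i<0$ for some $i\geq k$. Then $d\neq0$ by (\ref{eq:area}), and (\ref{eq:index}) gives
\[
1=m(v,d)>(a_i-1)+(1-c)\geq1,
\]
which is absurd. So the variables $z_k,\dots,z_n$ occur in $W$ only with non-negative exponents. Setting them equal to zero does not change the coefficient of $z^0q^d$ in any power of $W$.

The resulting Laurent polynomial has exponents in the lattice $\Z^{k-1}\times\Z^s$ of rank $M-1$. The vector $\sigma=(0;1,\dots,1)$ is primitive in this lattice, and $m(\sigma)=M$. Reducing the exponents modulo $\sigma$ gives a Laurent polynomial $f$ in $M-2$ variables. Every exponent of $W^N$ has $m=N$. Therefore the constant term of $f^N$ vanishes unless $N=Mj$, in which case it is the coefficient of $z^0(q_1\cdots q_s)^j$ in $W^{Mj}$. This contradicts Lemma \ref{lemma:variables}.
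\end{proof}

\section{Proofs of the Corollaries}\label{section:corollaries}

\begin{proof}[Proof of Corollary \ref{corollary:polydisc}]
We have $P(b)\subset C^{2i}(b_i)\times\C^{n-i}$. Apply Theorem \ref{theorem:main} with $s=k=i$ and $n_l=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:reducible}]
The first assertion is again Theorem \ref{theorem:main} with $s=k=i$. Now let $a_i>2a_1$ and $a_i>a_{i-1}$. By (\ref{eq:fold}), $P(a_1,a_i)\into C^4(R)$ for some $R<a_i$, and we may take $R\geq a_{i-1}$. Take the product of this embedding with the inclusions of the other factors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:ball}]
Theorem \ref{theorem:main} with $s=1$ and $k=n$ gives
\[
\rho(a)\geq(n-1)a_1+\min(a_n,2a_1).
\]
A product of balls lies in the ball whose capacity is the sum of their capacities. Applying Theorem \ref{theorem:embedding} to $P(a_1,a_{n-1},a_n)$ therefore gives
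\[
\rho(a)\leq a_1+\dots+a_n-(a_{n-1}-a_1).
\]
Under the hypotheses of (i) the two bounds agree. This proves (i), and also the ``if'' part of (ii). If $a_{n-1}>a_1$, the upper bound shows that the inclusion is not optimal. If $a_n>2a_1$, the same follows by applying (\ref{eq:fold}) to $P(a_1,a_n)$.
\end{proof}

\section{Holomorphic discs and the Fukaya algebra}\label{section:discs}

We work under the hypotheses of Theorem \ref{theorem:potential}. Choose $\epsilon>0$ so that the embedding is defined near the closure of $P^+=P(a_1+2\epsilon,\dots,a_n+2\epsilon)$. By the extension after restriction principle (see \cite{Sc}, Section 2), there is a compactly supported Hamiltonian diffeomorphism $\phi$ of $\C^n$ with $\phi(\overline{P^+})\subset Y$. If $k<n$, we replace the factor $\C^{n-k}$ of $Y$ by a large ball $B^{2n_{s+1}}(R_{s+1})$, where $n_{s+1}=n-k$. In this section $l$ runs over all factors, including this one. If $k=n$, we put $d_{s+1}=0$ below.

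Choose $R'$ larger than all $R_l$, so that $\prod_lB^{2n_l}(R')$ contains $\overline{P^+}$ and the support of a Hamiltonian isotopy to $\phi$. This product is the complement of the divisors at infinity $D_l$ in
\[
(X,\omega)=\prod_l\mathbb{CP}^{n_l},
\]
where lines have area $R'$. Let $J_X$ be the standard complex structure of $X$. Put $\alpha_i=a_i+\epsilon$ and
\[
T=\{\pi|z_i|^2=\alpha_i\text{ for all }i\},\qquad L=\phi(T).
\]
We identify $\beta\in H_2(X,L;\Z)$ with the pair $(v,d)$, where $v=\partial\beta\in H_1(L;\Z)\cong H_1(T;\Z)=\Z^n$ and $d_l=\beta\cdot D_l$. The Maslov index is $\mu(\beta)=2m(v,d)$.

Call $\beta$ \textit{$J$-effective} if it is a sum of classes of $J$-holomorphic spheres and $J$-holomorphic discs with boundary on $L$. We normalize $\dd^c$ so that $\dd^c\log|\zeta|$ has integral $1$ over the unit circle. We also fix a smooth convex function $\chi$ with $\chi(x)=0$ for $x\leq-\frac12$ and $\chi(x)=x$ for $x\geq\frac12$.

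\begin{lemma}\label{lemma:area}
There is an $\omega$-compatible almost complex structure $J_1$ on $X$ such that every $J_1$-effective class has $d_l\geq0$ for all $l$ and satisfies (\ref{eq:area}).
\end{lemma}

\begin{proof}
We first stretch a collar in each factor of $P^+$. Fix $H>0$, and choose a diffeomorphism $\varrho_i:(-\infty,H]\to(0,a_i+2\epsilon]$ with $\varrho_i(r)=\alpha_ie^{2r}$ for $r\leq0$. Give the $i$-th factor the holomorphic coordinate $\zeta_i$ which has the same argument as $z_i$ and whose logarithmic radius $r_i=\log|\zeta_i|$ satisfies $\pi|z_i|^2=\varrho_i(r_i)$. Then
\[
T=\{r_1=\dots=r_n=0\},\qquad\omega=\ddc f,\qquad f=\sum_if_i(r_i),\qquad f_i(r)=\int_0^r\varrho_i.
\]
Transport this complex structure by $\phi$. Extend it to a compatible $J_1$ on $X$ which equals $J_X$ outside a compact subset $K\subset Y$. Positivity of intersections gives $d_l\geq0$.

Next we shrink the ambient form. On the $l$-th factor of $X$, write $\omega=\dd(\varrho\,\vartheta)$, where $\varrho=\pi|z|^2\leq R'$ and $\vartheta$ is the Hopf connection form. Replace it by $\dd(g_l(\varrho)\vartheta)$, where $g_l'>0$, $g_l(R')=R_l$, and $g_l(\varrho)=\varrho$ on the projection of $K$. The resulting form $\omega_R$ on $X$ is compatible with $J_X$ and equals $\omega$ on $K$. It is therefore compatible with $J_1$, and
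\[
\omega_R(\beta)=\sum_i\alpha_iv_i+\sum_lR_ld_l.
\]

Given $I\subset\{1,\dots,n\}$, put $\ell=1+\sum_{i\in I}a_ir_i$. Both $f_i(r)$ and $f_i(r)-a_ir$ are at least $\epsilon r$ for $r\geq0$, and at least $-\alpha_i/2$ for $r\leq0$. So if $H$ is large, then $f-\ell>1$ on $\partial P^+$ for every $I$. Also, $\ell$ is pluriharmonic away from $\{\prod_{i\in I}\zeta_i=0\}$, and tends to $-\infty$ along this set. Hence $h=\chi(\ell-f)$ is a smooth function with compact support in $P^+$, and
\[
\omega+\ddc h=(1-\chi')\,\omega+\chi''\,\dd(\ell-f)\wedge\dd^c(\ell-f)\geq0.
\]
Transport $h$ by $\phi$ and extend it by zero. Near $L$ we have $h=\ell-f$. For a $J_1$-holomorphic disc $u$ in the class $(v,d)$, Stokes' theorem gives
\[
0\leq\int u^*(\omega_R+\ddc h)=\omega_R(\beta)+\sum_{i\in I}a_iv_i-\sum_i\alpha_iv_i=\sum_{i\in I}a_iv_i+\sum_lR_ld_l.
\]
Taking $I=\{i\mid v_i<0\}$ gives (\ref{eq:area}). Spheres have $v=0$, and (\ref{eq:area}) is preserved under sums.
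\end{proof}

We will compare $J_1$ with $J_0=\phi_*J_X$, for which $L$ is a toric fibre. By Cho--Oh \cite{CO}, $H_2(X,L;\Z)$ has a basis consisting of $n_l+1$ \textit{basic classes} for each factor, whose sum is the class of a line in that factor. Every $J_0$-effective class is a non-negative combination of basic classes. Each basic class has Maslov index $2$, its moduli space is regular, and its boundary evaluation map has degree $\pm1$.

Let $A=H^*(L;\R)$. This is the exterior algebra on the basis $e_1,\dots,e_n$ of $H^1(L;\R)$ dual to the coordinates $v_i$. Fix an orientation and a spin structure on $L$.

\begin{theorem}[Fukaya \cite{Fu}]\label{theorem:Fukaya}
Let $E>0$. There is a submonoid $G\subset H_2(X,L;\Z)$, whose non-zero elements have positive area and which has finitely many elements of area less than $E$. For each such element $\beta$ and each $p\geq0$ there are linear maps
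\[
\mm^t_{p,\beta},\ \mathfrak c^t_{p,\beta}:A^{\otimes p}\to A
\]
of degrees $2-p-\mu(\beta)$ and $1-p-\mu(\beta)$, depending smoothly on $t\in[0,1]$, with the following properties.
\begin{itemize}
\item[(i)] They satisfy, class by class, the equations of a pseudo-isotopy of $A_\infty$ algebras. For $\beta=0$ the only non-zero map is $\mm^t_{2,0}$, which is the cup product with the usual sign.
\item[(ii)] For $\beta\neq0$ they are cyclically symmetric with respect to the Poincar\'e pairing, and they vanish if one of the inputs is $1$.
\item[(iii)] (Divisor axiom) For inputs $y_1,\dots,y_p\in A$,
\[
\sum_{\nu=0}^p\mm^t_{p+1,\beta}(y_1,\dots,y_\nu,e_i,y_{\nu+1},\dots,y_p)=v_i\,\mm^t_{p,\beta}(y_1,\dots,y_p),
\]
and the same holds for $\mathfrak c^t$.
\item[(iv)] For $t\in\{0,1\}$, the map $\mm^t_{p,\beta}$ vanishes unless $\beta$ is $J_t$-effective. If $\mu(\beta)=2$, the class $\beta$ is not a sum of two non-zero $J_t$-effective classes, and its moduli space is regular, then $\mm^t_{0,\beta}\in H^0(L;\R)=\R$ is the degree of the boundary evaluation map, up to sign.
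\end{itemize}
\end{theorem}

This is \cite{Fu}, Theorem 11.1 and Lemma 13.1, transferred to cohomology as in \cite{Fu}, Section 10. See also \cite{Yu}, Section 6, for the labelling by relative classes and the divisor axiom for pseudo-isotopies. We use a flat metric on $L$ for the transfer. Its harmonic forms are closed under the wedge product, which gives the last statement of (i).

\section{The cyclic chain model}\label{section:cyclic}

Along the path from $J_0$ to $J_1$, discs of Maslov index $\leq0$ may appear and change the disc counts. In this section we define quantities which do not change. They play the role of the higher equivariant classes in \cite{FL}. The construction is a Chern character defined by descent in the periodic cyclic complex, in the manner of Quillen \cite{Qu}.

Let $(\cR,\dd)$ be a graded-commutative dg algebra over $\R$. Let $e_I$, $I\subset\{1,\dots,n\}$, be the monomial basis of $A$. Let $\cT$ be the algebra of non-commutative power series over $\cR$ in variables $x_I$ of degree $1-|I|$. Put
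\[
\xx=\sum_Ix_I\otimes e_I\in\cT\otimes A,
\]
an element of degree $1$. Let $\tr:\cT\otimes A\to\cT$ take the coefficient of $e_1\cdots e_n$, and put $\tau=\tr\xx$. A map $\mm:A^{\otimes p}\to A$ defines a continuous derivation of $\cT$ by $\xx\mapsto-\mm(\xx,\dots,\xx)$, with Koszul signs. This derivation changes the length of words by $p-1$. The cup product gives $\xx\mapsto-\xx^2$.

Let $\Omega$ be the space of non-commutative one-forms on $\cT$ over $\cR$, modulo graded commutators. It is spanned topologically by the elements $w\,\delta x_I$, where $w$ is a word. There are maps of degree zero
\[
\delta:\cT\to\Omega,\qquad\bb:\Omega\to\cT,\qquad\bb(w\,\delta w')=[w,w'],
\]
where $\delta$ is the de Rham differential. Derivations of $\cT$ act on $\Omega$ by the Lie derivative, and they commute with $\delta$ and $\bb$.

Identify $w\,\delta x_I$ with the word $wx_I$, and let $\gamma$ be the signed cyclic rotation of words. On words of length $p\geq1$ we then have $\bb=1-\gamma$ and $\delta=1+\gamma+\dots+\gamma^{p-1}$. Hence
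\begin{equation}\label{eq:exact}
\ker\bb=\im\delta,\qquad\ker\delta=\cR\oplus\im\bb.
\end{equation}

Let $Q$ be a continuous $\cR$-linear derivation of $\cT$ of degree $1$, and put $\cD=\dd+Q$. We say that $Q$ is \textit{traced} if
\[
\cD^2=0\quad\text{and}\quad\cD\tau\in\cR\oplus\im\bb.
\]
For such a $Q$ we define $f_j\in\cT$, $\eta_j\in\Omega$ and $\ch_j\in\cR$ by
\begin{equation}\label{eq:descent}
f_1=\tau,\qquad\cD f_j=\ch_j+\bb\eta_j,\qquad\cD\eta_j=\delta f_{j+1}.
\end{equation}
We require that $f_j$ is $\gamma$-invariant without constant term, and that $\eta_j\in\im(1-\gamma)$.

\begin{lemma}\label{lemma:descent}
These conditions have a unique solution, and $\dd\ch_j=0$. Moreover, $\ch_j$ is the constant term of
\begin{equation}\label{eq:formula}
Q\,(h'QhQ)^{j-1}\tau,
\end{equation}
where $h:\cT\to\Omega$ and $h':\Omega\to\cT$ are $\cR$-linear maps which preserve the length of words, are defined over $\R$, and do not depend on $Q$ or $\dd$.
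\end{lemma}

\begin{proof}
Suppose that $\cD f_j\in\cR\oplus\im\bb$. Since $\bb$ maps $\im(1-\gamma)$ bijectively onto $\im\bb$, this determines $\ch_j$ and $\eta_j$. Applying $\cD$ gives $\dd\ch_j+\bb\cD\eta_j=0$, so both summands vanish. By (\ref{eq:exact}), $\cD\eta_j=\delta f_{j+1}$ for a unique invariant $f_{j+1}$ without constant term. Then $\delta\cD f_{j+1}=0$, so $\cD f_{j+1}\in\cR\oplus\im\bb$ and the induction continues.

The words of positive length split as $\ker(1-\gamma)\oplus\im(1-\gamma)$. Let $h$ be the projection to the second summand followed by the inverse of $\bb$. Let $h'$ be the projection to the first summand followed by the inverse of $\delta$. Since $\dd$ preserves the splitting, $\dd f_j$ has no constant term, $h\,\dd f_j=0$ and $h'\dd\eta_j=0$. Thus $\eta_j=hQf_j$ and $f_{j+1}=h'Q\eta_j$, which gives (\ref{eq:formula}).
\end{proof}

We need the value of $\ch_j$ in the simplest case.

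\begin{lemma}\label{lemma:commutative}
Suppose that $\dd=0$ and $Q\xx=-F-\xx^2$, where $F\in\cR\otimes A$ has degree $2$. Then $Q$ is traced, and $\ch_j=-\tr(F^j)/j!$.
\end{lemma}

\begin{proof}
Put $y=\xx^2$. The element $F$ is central, so $Qy=0$ and $Q^2=0$. For any polynomial $g$ in $y$ and $F$, the Leibniz rule and the cyclic symmetry of $\tr$ give
\begin{align*}
Q\tr(\xx g)&=-\tr\big((F+y)g\big),&\bb\tr(\xx g\,\delta\xx)&=2\tr(yg),\\
Q\tr(\xx g\,\delta\xx)&=-\tr\big((F-y)g\,\delta\xx\big),&\delta\tr(\xx g)&=\tr\big((g+2y\,\partial_yg)\,\delta\xx\big).
\end{align*}
The first line with $g=1$ shows that $Q$ is traced. Define
\[
g_j=(j-1)!\sum_{\nu=0}^{j-1}\frac{(-y)^\nu F^{j-1-\nu}}{(j-1-\nu)!\,(j+\nu)!},\qquad
u_j=(j-1)!\sum_{\nu=1}^{j}\frac{\nu\,(-y)^{\nu-1}F^{j-\nu}}{(j-\nu)!\,(j+\nu)!}.
\]
Then $g_1=1$, and comparing coefficients gives
\[
(F+y)g_j=\frac{F^j}{j!}+2yu_j,\qquad(F-y)u_j=g_{j+1}+2y\,\partial_yg_{j+1}.
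\]
The first identity uses $(j-\nu)-(j+\nu)=-2\nu$. The second uses $(\nu+1)(j-\nu)+\nu(j+\nu+1)=j(2\nu+1)$. It follows that
\[
f_j=\tr(\xx g_j),\qquad\eta_j=-\tr(\xx u_j\,\delta\xx),\qquad\ch_j=-\tr(F^j)/j!
\]
solve (\ref{eq:descent}). The normalizations hold because $\gamma$ acts on $\tr(\xx^pF^\nu)$ by $(-1)^{p-1}$.
\end{proof}

\section{Proof of Theorem \ref{theorem:potential}}\label{section:proof}

Let $\sigma\in H_2(X,L;\Z)$ be the sum of the classes of lines in the first $s$ factors. Thus $\partial\sigma=0$ and $m(\sigma)=M$. Fix $j_0\geq1$, and apply Theorem \ref{theorem:Fukaya} with $E>\omega(j_0\sigma)$.

\subsection{Defining the invariants}

Let $\Lambda$ be the real monoid algebra of $G$, with basis $Z^\beta$ of degree $\mu(\beta)$, modulo the classes of area at least $E$. Adjoin odd variables $\theta_1,\dots,\theta_n$ of degree $1$, and define
\[
\cR=\Lambda[\theta_1,\dots,\theta_n]\otimes\Omega^*([0,1]),\qquad\dd=\dd_Z+\dd_t,\qquad\dd_ZZ^\beta=\sum_iv_i\theta_iZ^\beta.
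\]
Here $\dd_Z\theta_i=0$, and $\dd_t$ is the de Rham differential of $[0,1]$.

Let $Q_\beta$ and $C_\beta$ be the derivations defined by $\sum_p\mm^t_{p,\beta}$ and $\sum_p\mathfrak c^t_{p,\beta}$. With the appropriate overall sign for the $C_\beta$, the pseudo-isotopy equations say that
\[
(\dd_t+Q')^2=0,\qquad\text{where }Q'=\sum_\beta Z^\beta(Q_\beta+\dd t\,C_\beta).
\]
Let $\partial_i$ be the derivation of $\cT$ with $\partial_i\xx=e_i$, and set
\[
Q=Q'-\sum_i\theta_i\partial_i.
\]

\begin{lemma}
The derivation $Q$ is traced.
\end{lemma}

\begin{proof}
The divisor axiom says that $[\partial_i,Q_\beta]=v_iQ_\beta$ and $[\partial_i,C_\beta]=v_iC_\beta$. Hence the operator $\dd_Z-\sum_i\theta_i\partial_i$, whose square is zero, anticommutes with $\dd_t+Q'$. This gives $\cD^2=0$.

For $\beta\neq0$ and $p\geq1$, Theorem \ref{theorem:Fukaya}, (ii) shows that the outputs of $\mm^t_{p,\beta}$ and $\mathfrak c^t_{p,\beta}$ pair trivially with $1$. So they have no component in $H^n(L;\R)$. It follows that $\cD\tau$ is the sum of a constant and $-\tr(\xx^2)\in\im\bb$.
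\end{proof}

For $1\leq j\leq j_0$, let $\Pi_j(t)$ be the coefficient of $Z^{j\sigma}\theta_1\cdots\theta_n$ in the restriction of $\ch_{Mj+n}$ to $t$. Since $\partial\sigma=0$, the image of $\dd_Z$ has no $Z^{j\sigma}$-component. The equation $\dd\ch_{Mj+n}=0$ therefore implies that
\begin{equation}\label{eq:invariance}
\Pi_j(0)=\Pi_j(1).
\end{equation}

\subsection{The degree count}

For $t\in\{0,1\}$, define
\[
W_t=\sum_{m(\beta)=1,\ d_{s+1}(\beta)=0}\mm^t_{0,\beta}\,Z^\beta\in\Lambda.
\]

\begin{lemma}\label{lemma:count}
Let $t\in\{0,1\}$ and $N=Mj$. Then $\Pi_j(t)$ is the coefficient of $Z^{j\sigma}$ in $\pm W_t^N/N!$, where the sign does not depend on $t$.
\end{lemma}

\begin{proof}
Every $J_t$-effective class has $d_{s+1}\geq0$. So only classes with $d_{s+1}=0$ can contribute to the coefficient of $Z^{j\sigma}$. Every such non-zero class has $m\geq1$. For $t=0$ this follows from the description of the basic classes, and for $t=1$ from Lemma \ref{lemma:area} and (\ref{eq:positive}).

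Expand (\ref{eq:formula}) for $\ch_{N+n}$, and consider a term which contributes to $\Pi_j(t)$. It involves $2(N+n)-1$ summands of $Q$, which are of four kinds.
\begin{itemize}
\item There are exactly $n$ summands $\theta_i\partial_i$. Each lowers the length by $1$.
\item There are $n'$ summands coming from maps $\mm^t_{0,\beta}$. Each lowers the length by $1$. Their outputs have degree $2-2m(\beta)\geq0$, so they have $m(\beta)=1$ and come from $W_t$.
\item There are $n''$ summands coming from the cup product. Each raises the length by $1$.
\item There are $n'''$ summands coming from maps $\mm^t_{p,\beta}$ with $p\geq1$ and $\beta\neq0$. None of them lowers the length.
\end{itemize}
The word $\tau$ has length $1$ and the result has length $0$, so $n''\leq n+n'-1$. Adding Maslov indices gives $n'+n'''\leq N$. Hence
\[
2(N+n)-1=n+n'+n''+n'''\leq2(n+n')-1+n'''\leq2(N+n)-1-n'''.
\]
So $n'''=0$. This means that $\Pi_j(t)$ is unchanged if we replace $Q$ in (\ref{eq:formula}) by the derivation
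\[
\xx\mapsto-F-\xx^2,\qquad F=W_t+\sum_i\theta_ie_i.
\]
The expression (\ref{eq:formula}) does not involve $\dd$, so we can evaluate it by Lemma \ref{lemma:commutative}. The result is
\[
-\frac{\tr(F^{N+n})}{(N+n)!}=\pm\frac{W_t^N}{N!}\,\theta_1\cdots\theta_n.\qedhere
\]
\end{proof}

\subsection{Completion of proof}

The class $\sigma$ is the sum of the $M$ basic classes of the first $s$ factors, and the basic classes are linearly independent. By Theorem \ref{theorem:Fukaya}, (iv), each of these $M$ classes occurs in $W_0$ with coefficient $\pm1$. So the coefficient of $Z^{j\sigma}$ in $W_0^{Mj}$ is
\[
\varepsilon^j\,\frac{(Mj)!}{(j!)^M}
\]
for some sign $\varepsilon$ independent of $j$. By (\ref{eq:invariance}) and Lemma \ref{lemma:count}, the same holds for $W_1$ when $j\leq j_0$.

Write $Z^{(v,d)}=z^vq^d$. By Lemma \ref{lemma:area}, the exponents of $W_1$ lie in $S$. After multiplying $W_1$ by an $M$-th root of $\varepsilon$, we obtain a point of $\C^S$ which satisfies the equations of Theorem \ref{theorem:potential} for all $j\leq j_0$.

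The finite set $S$ does not depend on $j_0$. As $j_0$ grows, the solution sets thus form a decreasing sequence of non-empty algebraic subsets of $\C^S$. Such a sequence stabilizes, so there is a solution for all $j$ at once.\qed

\section{Embedding a polydisc along a quadric}\label{section:quadric}

The embedding of Theorem \ref{theorem:embedding} places the two larger factors of the polydisc inside the quadric $\{z_1=z_2z_3\}$ and the smallest factor in its normal direction. The geometric picture is that of Biran's decomposition \cite{Bi}, as used by Opshtein \cite{Op}. We produce the embedding from K\"ahler potentials, following a method of McDuff--Polterovich \cite{MP} and Witt Nystr\"om \cite{WN}.

\begin{proof}[Proof of Theorem \ref{theorem:embedding}]
Put $\lambda(z)=\frac12\log(1+|z|^2)$ on any $\C^p$, so that $(\C^p,R\,\ddc\lambda)$ is symplectomorphic to $B^{2p}(R)$. Choose $\alpha>a_1$ and $\alpha'>a_3$ with $2\alpha+\alpha'<R$. For $t>0$, consider the strictly plurisubharmonic function
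\[
\psi_t(z)=\alpha\,\lambda\left(\frac{z_1-z_2z_3}{t}\right)+\alpha'\lambda(z_1,z_2,z_3)
\]
and the automorphism $\Psi_t(w)=(w_2w_3+tw_1,w_2,w_3)$ of $\C^3$. We have
\[
1+|w_2w_3|^2+|w_2|^2+|w_3|^2=(1+|w_2|^2)(1+|w_3|^2).
\]
So as $t\to0$, the functions $\psi_t\circ\Psi_t$ converge smoothly on compact sets to
\[
\psi_0(w)=\alpha\lambda(w_1)+\alpha'\lambda(w_2)+\alpha'\lambda(w_3).
\]

The manifold $(\C^3,\ddc\psi_0)$ is symplectomorphic to $B^2(\alpha)\times B^2(\alpha')\times B^2(\alpha')$, which contains $P(a)$ as a relatively compact subset. Apply Moser's argument to the linear path from $\psi_0$ to $\psi_t\circ\Psi_t$. For small $t$ the Moser vector field is small on a fixed compact neighbourhood of $P(a)$, so its flow is defined on $P(a)$ up to time $1$. Fixing such a $t$, we obtain a symplectic embedding of $P(a)$ into $(\C^3,\ddc\psi_t)$ with image in a compact set $K$.

The quadric has degree $2$, so $\psi_t\leq(2\alpha+\alpha')\lambda+\mathrm{const}$. Thus $R\lambda-\psi_t\to+\infty$ at infinity. For a large constant $C$, and with $\chi$ as in Section \ref{section:discs}, the regularized maximum
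\[
\psi=\psi_t+\chi(R\lambda-C-\psi_t)
\]
is strictly plurisubharmonic. It equals $\psi_t$ near $K$ and $R\lambda-C$ outside a compact set. By Moser's argument with compact support, $(\C^3,\ddc\psi)$ is symplectomorphic to $(\C^3,R\,\ddc\lambda)$, and hence to $B^6(R)$.
\end{proof}

\begin{remark}
The construction fits Theorem \ref{theorem:potential}. For $Y=B^6(R)$ and $a_1=1$, the exponents of
\[
W=z_1+z_2+z_3+\frac{q}{z_1^2}\left(\frac1{z_2}+\frac1{z_3}\right)
\]
satisfy (\ref{eq:area}) exactly when $R\geq2+a_3$. By Vandermonde's identity, the coefficient of $z^0q^j$ in $W^{4j}$ is
\[
\sum_{\nu=0}^j\frac{(4j)!}{(2j)!\,(\nu!)^2\,((j-\nu)!)^2}=\frac{(4j)!}{(j!)^4}.
\]
The standard potential $z_1+z_2+z_3+q/(z_1z_2z_3)$ has the same coefficients, but it requires $R\geq1+a_2+a_3$, as the inclusion does.
\end{remark}

\end{document}
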